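# On Klingler's inequality b₂ + b₄ > 0: a short proof in special cases, an error in the general argument, and a Kähler group with b₂ = 0

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let X be a compact connected Kähler manifold, Γ = π₁(X), and bᵢ(Γ) = dim Hⁱ(Γ,ℝ). The main theorem of Klingler's preprint [K] asserts that if some ρ: Γ → GL(n,ℂ) has unbounded image, then

**(K)** b₂(Γ) + b₄(Γ) > 0, and if b₂(Γ) = 0 then the bounded cohomology H⁴_b(Γ,ℝ) is nonzero.

**I do not prove this assertion at full strength.** The argument in [K] rests on a false positivity theorem, and I know of no other proof and no counterexample. This paper gives a short proof in special cases and shows that two natural routes to the general case fail.

**Known results.** One has b₂(Γ) > 0 in each of these situations:

- H¹(Γ,W) ≠ 0 for some finite-dimensional representation W. This follows from Simpson's hard Lefschetz theorem [S]; see [KKM, §3].
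- Γ does not have property (T) (Reznikov [R]).
- X has a nonconstant period map to a Hermitian symmetric domain [R].
- X carries an irreducible rigid unbounded variation of Hodge structure with an interior Hodge number equal to 1 (Klingler–Koziarz–Maubon [KKM]).

**Theorem A.** *Statement (K) holds in each of the following cases.*

1. *Γ has an unbounded representation of dimension n ≤ 4.*
2. *X carries a G-variation of Hodge structure with Zariski-dense monodromy, where G is a connected noncompact simple adjoint group and dim F²𝔤_ℂ ≤ 1.*

Case 2 includes the twistor spaces of all quaternionic symmetric spaces of noncompact type. The proof combines the factorization idea of [KKM] with an observation recorded for Sp(n,1) in [K]. It needs no root computations.

**Proposition B.** *The positivity theorem [K, Theorem 4] is false. Moreover, the general assertion (K) implies that no cocompact lattice in the split real group E₈ is Kähler. The symmetric space of that group has no nonzero invariant form of degree 2 or 4.*

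One could hope to avoid degree four by proving b₂(Γ) > 0 directly. This is impossible.

**Theorem C.** *There is a smooth complex projective variety whose fundamental group Γ has an unbounded linear representation and satisfies b₂(Γ) = 0.*

To my knowledge, Proposition B and Theorem C are new. Theorem C disproves the non-virtual form of the Carlson–Toledo conjecture, that every infinite Kähler group has b₂ > 0. It does not decide the form that allows passage to finite-index subgroups.

## 2. Proof of Theorem A

Assume b₂(Γ) = 0. We use three classical facts.

- **Hopf.** A class in H²(X,ℝ) that vanishes on π₂(X) comes from Γ, so here it is zero.
- **Gromov [Gr].** Reduce a flat bundle with real reductive linear structure group to a maximal compact subgroup K. The real characteristic classes of this K-bundle come from H*_b(Γ,ℝ).
- **Griffiths.** For a polarized complex variation of Hodge structure E, the line bundle det Fᵖ has a semipositive Chern form ωₚ, defined by the flat Hermitian form. Its rank at each point is that of the Plücker map f: X̃ → ℙᴺ of Fᵖ.

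So it suffices to find a nonzero characteristic class of a K-reduction in H⁴(X,ℝ).

**Lemma 1.** *If Fᵖ is not flat, then ωₚ² is not identically zero.*

*Proof.* Otherwise f is nonconstant and has rank at most one. By Remmert's rank theorem, f maps the germ of X̃ at each point onto an irreducible curve germ. The germs so obtained form a connected Riemann surface R, with their normalizations as charts. It is Hausdorff by the identity theorem.

Thus f = ψ∘g with g: X̃ → R surjective. We have ωₚ = g\*η, where η ≥ 0 is a Chern form of ψ\*𝒪(−1). If R were compact, this bundle would have negative degree. So R is noncompact, hence aspherical, and the nonzero class [ωₚ] vanishes on π₂(X). This contradicts Hopf's theorem. ∎

The form ωₚ² is semipositive. Integrating against a power of the Kähler form shows that any nonempty sum of the forms in Lemma 1 has nonzero class.

**Case 1.** All groups H¹(Γ,W) vanish. Hence ρ is semisimple, with rigid irreducible summands. An unbounded summand underlies a polarized complex variation E = E⁰ ⊕ … ⊕ Eʷ, by [S]. Here w ≥ 1, all Hodge numbers are positive, and no proper nonzero Fᵖ is flat.

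If w = 1, then [ω₁] ≠ 0 is a characteristic class of the K-reduction, contradicting b₂ = 0.

Suppose an interior Eᵖ is a line. The relation θ∧θ = 0 for the Higgs field says that each entry of θ|Eᵖ wedges to zero with each entry of θ|Eᵖ⁺¹. These one-forms are therefore generically proportional. So ωₚ has rank at most one, contradicting Lemma 1.

Only the Hodge numbers (1,2,1) remain. Then E⁰ ⊕ E² is associated with the K-reduction, and

ch₂(E⁰ ⊕ E²) = ½[ω₁² + ω₂²] ≠ 0.

**Case 2.** Write 𝔤_ℂ = ⊕𝔤ᵖ, so that 𝔨_ℂ is the even part. The adjoint local system is irreducible.

If F² = 0, then 𝔤¹ is a K-module and [ω₁] contradicts b₂ = 0. Otherwise F² = 𝔤² is a line, and 𝔤² ⊕ [𝔤²,𝔤⁻²] ⊕ 𝔤⁻² is an ideal of 𝔨_ℂ. Its associated bundle is F² ⊕ ℂ ⊕ (F²)⁻¹, whose ch₂ is [ω₂²] ≠ 0. ∎

## 3. Proof of Proposition B

Theorem 4 of [K] claims that the Pontryagin form p₁(ℱ) of ℱ = G ×_K 𝔨 pulls back to a nonpositive form under every period map.

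Take G = SU(2,5). Let X be a smooth compact quotient of G/K with its tautological variation, whose monodromy is Zariski dense. Let E⁺ and E⁻ be the Hodge bundles, of ranks 2 and 5. Since ℱ_ℂ ⊕ ℂ = End E⁺ ⊕ End E⁻,

p₁(ℱ) = 4 ch₂(E⁺) + 10 ch₂(E⁻) − c₁(E⁺)² − c₁(E⁻)².

Also ch(E⁺) + ch(E⁻) = 7 as invariant forms. Put η = c₁(E⁺), which is a Kähler form up to sign.

- On the complex 2-ball of SU(2,1) ⊂ G, the bundle E⁻ is a line plus a flat bundle. Hence ch₂(E⁻) = η²/2 and p₁(ℱ) = η².
- On the 2-ball of SU(1,2) ⊂ G, the roles are exchanged, and p₁(ℱ) = −5η².

So the form takes both signs. The error occurs in [K, §6], where the Killing form of 𝔨 is evaluated using the normalization of the Killing form of 𝔤.

For split E₈, the algebra 𝔨 = 𝔰𝔬(16) is simple and has full rank. By Borel's formula, the algebra of invariant forms on G/K is the algebra of W_K-invariant polynomials modulo the W_G-invariants of positive degree, with degrees doubled. There is no linear invariant, and the only quadratic one is W_G-invariant. So degrees 2 and 4 vanish.

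Below the real rank 8, the cohomology of a cocompact lattice consists of invariant forms [BW, Ch. VII]. Such a lattice therefore has b₂ = b₄ = 0, and (K) would forbid it from being Kähler. ∎

## 4. Proof of Theorem C

We take the fundamental group of a space of elliptic surfaces and impose a few local relations. The result is still a projective group, and it contains large subgroups with the rational cohomology of non-Hermitian arithmetic groups. For earlier work on discriminant complements, see [CT] and [Lö].

### 4.1. The family and the quoted results

Fix a large even integer k. Let V be the space of pairs P = Σpᵢtⁱ, Q = Σqⱼtʲ of degrees at most 4k and 6k. Each pair defines a Weierstrass surface over ℙ¹,

Y: y² = x³ + P(t)x + Q(t).

Let Δ ⊂ V be the hypersurface where Y is singular, and put

Π = π₁(V∖Δ) / ⟨⟨squares of meridians of Δ⟩⟩.

Let L ⊂ H₂(Y,ℤ) be the orthogonal complement of the fibre and the section, with the negative of the intersection form. A *root* is a vector of square 2. Meridians act on L as reflections in roots, so Π acts on L. The *local group* at a point of Δ is the image in Π of the local fundamental group of V∖Δ.

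**(a) Small singularities.** Suppose Y has ADE singularities of total Milnor number at most 4. The monomials tⁱ and xtⁱ with i ≤ 3 span the sum of their Tjurina algebras, so V deforms them versally. By [Br], the local fundamental group is the corresponding Artin group. Modulo squares it is the Weyl group, which acts faithfully on L.

At a prescribed t, a fibre of type I₂ imposes two conditions on (P,Q), and types III and I₃ impose three. Any other fibre through a singular point of Y imposes at least four. So outside a closed subset of codimension three, Y is smooth or has singularities A₁, 2A₁ or A₂.

The remaining open set V°, with order two along Δ, is an orbifold with fundamental group Π. Since H₂(V°,ℚ) = 0, Hopf's theorem gives

H₂(Π,ℚ) = 0. (1)

**(b) Clusters.** As base point take P = 0 and Q with simple real zeros t₁ < … < t₆ₖ. Colliding tⱼ and tⱼ₊₁ along the real axis gives an A₂ singularity. Its local group is generated by two meridians s₂ⱼ₋₁, s₂ⱼ, with vanishing cycles α₂ⱼ₋₁, α₂ⱼ.

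Colliding m ≤ 4k consecutive zeros gives the singularity y² = x³ + tᵐ, which we call an *m-cluster*. The 2(m−1) cycles involved form a basis of its Milnor lattice, and the corresponding sᵢ generate its local group. This is Gabrielov's basis for A₂ ⊗ Aₘ₋₁ [Ga]. With suitable ordering and signs,

(αᵢ,αᵢ) = 2, (αᵢ,αⱼ) = 1 if |i−j| = 1 or 2, and (αᵢ,αⱼ) = 0 otherwise. (2)

The following relations hold:

- (sᵢsⱼ)³ = 1 if |i−j| = 1 or 2;
- sᵢ and sⱼ commute if |i−j| ≥ 3;
- sₗ commutes with sₗ₋₁sₗ₋₂sₗ₋₁.

Indeed, each lies in a local group of type D₄ or 2A₂, where by (a) it can be checked on L.

The local groups of all m-clusters are conjugate, because the binary forms with one m-fold zero and otherwise simple zeros form a connected set.

**(c) Ebeling's theorem** [E, Ch. 5]. Let a nondegenerate lattice be spanned by a set of roots that is connected by scalar products ±1. Suppose the set contains the twelve basic cycles of a 7-cluster (the singularity E₁₂). Then its reflections generate the group of isometries that have real spinor norm one and act trivially on the discriminant group. In particular, this group has finite index in the isometry group and contains the reflection in every root.

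**(d) Borel's theorem** [B]. For m ≡ ±1 mod 6, the Milnor lattice Lₘ of an m-cluster is even unimodular of Witt index 2⌊m/6⌋. For large m, every finite-index subgroup of O(Lₘ) has H₂(·,ℚ) = 0.

### 4.2. The group Γ

Start with a general (P,Q), and let λ run once around a small circle. Define two loops by the following scalings, with all other coefficients fixed:

- c: pᵢ ↦ λ^(16−3i)pᵢ for i ≤ 5, and qⱼ ↦ λ^(24−3j)qⱼ for j ≤ 7;
- d: pᵢ ↦ λ^(10−2i)pᵢ for i ≤ 4, and qⱼ ↦ λ^(15−2j)qⱼ for j ≤ 7.

They define conjugacy classes in Π. At λ = 0 the surface has one singular point, of type E₁₄ for c and E₁₃ for d.

For c, replace (t,x,y) by (λ³t, λ⁸x, λ¹²y) and divide by λ²⁴. For d, use (λ²t, λ⁵x, λ^(15/2)y) and divide by λ¹⁵. The equation then extends holomorphically to λ = 0. We call the limiting affine surface the *bubble*. It is obtained by truncating (P,Q) at degrees (5,8) for c, and (5,7) for d.

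Exactly 16, respectively 15, zeros of 4P³ + 27Q² tend to t = 0. By Rouché's theorem they converge, after rescaling, to the zeros for the bubble. Hence, for small λ ≠ 0, singular points of Y can occur only near singular points of the bubble.

The rescaling shows that c acts as 1 on its Milnor lattice. It also shows that d acts on its Milnor lattice through y ↦ −y, hence as −1. These lattices are nondegenerate, of ranks 14 and 13, and local monodromy fixes their orthogonal complements. So c and d² act trivially on L.

Let ζ be the loop (λ²P, λ³Q), |λ| = 1. It is central and acts on L as −1. Define

Π′ = Π/⟨⟨c, d²⟩⟩ and Γ = Π′/⟨ζ⟩.

The representation Γ → O(L)/±1 ⊂ GL(L⊗L) has discrete image, which is infinite by (c). So it is unbounded.

### 4.3. Γ is a projective group

We use Bertini's theorem and the following Lefschetz theorem [GM, Part II, §1.2]: a general hyperplane section of a smooth connected quasi-projective variety of dimension at least three has the same fundamental group.

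Start with the weighted projective space (V∖0)/ℂ\*, with weights 2 on P and 3 on Q. The complement of Δ in its smooth locus has fundamental group π₁(V∖Δ)/⟨ζ⟩. None of the following steps changes this group.

1. Cut by general hyperplanes down to dimension 14. The result is smooth and meets the locus p₀ = … = p₅ = q₀ = … = q₇ = 0 transversally in general points. At one such point, normalize q₈ = 1 and use these 14 coefficients as coordinates. Blow up the point with the weights defining c, and call the exceptional divisor ℰ.
2. Take a general hyperplane section of the blown-up variety. Away from ℰ, it meets the locus p₀ = … = p₄ = q₀ = … = q₇ = 0 transversally in general points. Blow up one of them with the weights defining d, obtaining a divisor ℰ′ disjoint from ℰ.
3. Cut by general hyperplanes down to a surface S.

The meridians of ℰ and ℰ′ are c and d, and the points of these divisors parametrize bubbles.

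Remove from each divisor the points with nontrivial weighted stabilizer and the bubbles with more than a single node as singularities. These loci have codimension at least two in the divisor, so S misses them. By §4.2, the closure of Δ meets the rest of the divisor only at nodal bubbles. It does so transversally, because varying q₀ smooths the node.

Together with (a), this shows that S is smooth. Its boundary curve has normal crossings, except for ordinary cusps at the A₂ points. Give order two to Δ and ℰ′, and order one to ℰ. We obtain a smooth projective orbifold with fundamental group Γ and nontrivial isotropy groups ℤ/2, (ℤ/2)² and S₃.

These isotropy groups inject into O(L)/±1. Away from ℰ′ this follows from (a). Along ℰ′, the generators are d, which is −1 on a sublattice of rank 13, and possibly one reflection in that sublattice.

By Selberg's lemma, the orbifold therefore has a finite Galois cover S₀ that is a smooth projective surface. Let Φ be its Galois group. By Serre's construction, Φ acts freely on some simply connected smooth projective variety Z. Then (S₀ × Z)/Φ is smooth and projective, with fundamental group Γ.

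### 4.4. One local group is linear

From now on the sᵢ denote elements of Π′.

**Lemma 2.** *The group F = ⟨s₃,…,s₁₆⟩ acts faithfully on L.*

*Proof.* The group F is the image of the local group of the 8-cluster t₂,…,t₉. Let A be the space of pairs with deg P ≤ 5 and Q monic of degree 8 whose affine surface is smooth.

Given a compact subset of A, scale it by the weights of c, with λ small, and add the fixed higher terms of a polynomial with an 8-fold zero. By §4.2 this defines a homomorphism π₁(A) → Π′. Up to conjugacy its image is F, because A contains the generating meridians of (b). It sends the loops c and d, defined in A by the same formulas, to conjugates of c and d.

We now use K3 surfaces, following Looijenga's treatment of triangle singularities [Lo]. Consider pairs of degrees at most (5,8) that are minimal as Weierstrass data of degrees (8,12). They give exactly the elliptic K3 surfaces with a section and a fibre of type IV\*, III\* or II\* at infinity. These are the K3 surfaces polarized by U ⊕ E₆.

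By the Torelli theorem and the surjectivity of the period map [D], their coarse moduli space is M = 𝒟/O⁺(T). Here T = (U ⊕ E₆)^⊥ is the rank 14 Milnor lattice, and 𝒟 is its contractible period domain.

Two members of A give the same point of M exactly when they differ by a translation of t and a scaling with the weights of c. This action of ℂ ⋊ ℂ\* is free outside codimension two. The quotient of the free locus is an open set B ⊂ M, and π₁(B) = π₁(A)/⟨c⟩. The map 𝒟 → M is unramified over B, since local period maps give local sections.

The complement of B contains exactly two divisors.

- The first consists of nodal surfaces. Its meridian μ acts on T as a reflection.
- The second is q₈ = 0. Its meridian is d, because the rescaling for d turns q₈ = 1 into q₈ = λ. It acts on T as minus a reflection.

Both meridians have order two in O(T)/±1. The kernel of π₁(B) → O(T)/±1 is the fundamental group of the preimage of B in 𝒟. As 𝒟 is simply connected, this kernel is normally generated by μ² and d².

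So an element of π₁(A) acting trivially on T lies in the normal closure of c, d² and μ². Its image in Π′ is trivial. ∎

### 4.5. Large clusters have central kernel

Let m = 3k ± 1. Let Hₘ = ⟨s₁₅,…,s₂ₘ₊₁₂⟩ ⊂ Π′ be the group of the m-cluster t₈,…,tₘ₊₇.

**Lemma 3.** *The kernel of Hₘ → O(Lₘ) is central in Hₘ.*

The idea comes from the proof that K₂ is central in the stable Steinberg group [M, §5].

*Proof.* Let Λₗ be the free abelian group on the αᵢ with 3 ≤ i ≤ l and i ≠ 13, equipped with the form (2). By induction on l ≥ 16, we construct a homomorphism τ: Λₗ → Π′ such that, for all these i,

sᵢτ(v)sᵢ = τ(v − (v,αᵢ)αᵢ), (3)

τ(αᵢ) ∈ ⟨s₃,…,s_max(i,14)⟩. (4)

*Step 1: l = 16.* Put

e = α₃ − α₄ − α₅ + 2α₆ − 2α₈ + α₉ + α₁₀ − α₁₁.

By (2), (e,α₁) = 1, (e,α₁₃) = −1, and e is orthogonal to every other αᵢ. In particular (e,e) = 0.

Identify F with its image in O(L), using Lemma 2. For v ∈ Λ₁₆, let τ(v) be the Eichler transvection

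z ↦ z + (z,e)v − (z,v)e − ½(v,v)(z,e)e.

This is additive in v and satisfies (3). Writing s_r for the reflection in a root r ∈ Λ₁₆, we have

τ(r)s_r = s_(r−e). (5)

So (c) gives τ(Λ₁₆) ⊂ F, and also gives (4) for i ≤ 14. For i ≥ 15, (4) follows from the identity τ(αᵢ) = τ(αᵢ₋₁)sᵢτ(αᵢ₋₁)⁻¹sᵢ, a consequence of (3).

*Step 2: a commutation relation.* Let l ≥ 17 and suppose τ is defined on Λₗ₋₁. Put

s = sₗ, γ = αₗ₋₂ − αₗ₋₁, s_γ = sₗ₋₁sₗ₋₂sₗ₋₁.

The sublattice Λ⁰ = Λₗ₋₁ ∩ αₗ^⊥ is spanned by γ and the basis vectors αᵢ with i ≤ l−3. We claim that s commutes with τ(Λ⁰). For those αᵢ this follows from (4). For γ there are two cases.

- If l ≥ 18, then (3) gives τ(γ) = τ(αₗ₋₄)s_γτ(αₗ₋₄)⁻¹s_γ. Each factor commutes with s.
- If l = 17, apply (c) to α₃,…,α₁₄, γ. This set is connected because (γ,α₁₃) = 1. Its lattice is nondegenerate, being the orthogonal sum of the E₁₂ lattice and ℤ(γ+e). By (5), τ(γ) lies in ⟨s₃,…,s₁₄, s_γ⟩, which commutes with s.

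*Step 3: extension to αₗ.* Choose v ∈ Λₗ₋₁ with (v,αₗ) = 1, and put

w = τ(v) s τ(v)⁻¹ s.

By Step 2, w does not depend on v, and it commutes with τ(Λ⁰). Independence of v also shows that w commutes with sᵢ for 3 ≤ i ≤ l−3, i ≠ 13. From the definition,

sws = w⁻¹ and sτ(v)s = w⁻¹τ(v).

Now let {i,j} = {l−2, l−1}, in either order. Put

y₃ = τ(αᵢ − αⱼ), y₂ = sᵢy₃sᵢ = τ(−αⱼ), y₁ = sy₂s.

Conjugation by s fixes y₃ and exchanges y₁ and y₂. By the braid relation, conjugation by sᵢ fixes y₁ and exchanges y₂ and y₃. Since y₂ and y₃ commute, all three commute.

Taking v = αᵢ gives τ(αᵢ) = y₃y₂⁻¹ and w = y₁y₂⁻¹. Thus w commutes with τ(αᵢ), hence with all of τ(Λₗ₋₁). Also

sᵢwsᵢ = y₁y₃⁻¹ = wτ(αᵢ)⁻¹.

So setting τ(αₗ) = w extends τ and preserves (3) and (4).

*Step 4: centrality.* The vector r = e − α₃ is a root of the lattice spanned by α₄,…,α₁₁. By (2) this lattice is isometric to that of a 5-cluster, namely E₈. Formula (5) gives s₃ = τ(r)s_r, so (s₁τ(r)s_r)³ = 1.

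The element s₁ commutes with every sᵢ for i ≥ 4. Conjugate by an element of ⟨s₄,…,s₁₁⟩ taking r to α₄. Then conjugate successively along the path 4, 5, …, 12, 14, 15, …, using the group S₃ of each edge. We obtain

(s₁τ(αᵢ)sᵢ)³ = 1 for all i ≥ 4, i ≠ 13.

As sᵢ commutes with s₁ and inverts τ(αᵢ), this reads

sᵢ = s₁ τ(αᵢ) s₁ τ(αᵢ)⁻¹ s₁ τ(αᵢ). (6)

Let g ∈ Hₘ act trivially on Lₘ. It commutes with s₁, and by (3) it commutes with τ(Lₘ). By (6) it commutes with every generator of Hₘ. ∎

### 4.6. Vanishing of b₂

For a central extension 1 → C → G̃ → G → 1, the sequence H₂(G) → C → H₁(G̃) is exact. This gives the following principle.

**(∗)** If G̃ is generated by involutions and H₂(G,ℚ) = 0, then C is torsion. Consequently G̃ and G have the same rational homology.

By Lemma 3, (c), (d) and (∗), the kernel of Hₘ → O(Lₘ) is torsion and H₂(Hₘ,ℚ) = 0.

**First, H₂(Π′,ℚ) = 0.** Let N = ⟨⟨c,d²⟩⟩ ⊂ Π. By (1) and the five-term exact sequence, H₂(Π′,ℚ) injects into (N/[Π,N]) ⊗ ℚ. The group N/[Π,N] is central in Π/[Π,N] and is generated by c and d².

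Let H̃ ⊂ Π/[Π,N] be generated by the meridians s₁₅,…,s₂ₘ₊₁₂. It is a central extension of Hₘ generated by involutions, so its kernel is torsion by (∗). Both c and d² are conjugate into the local group of an 8-cluster. Being central, they lie in this kernel. Thus N/[Π,N] is torsion, as required.

**Second, ζ has finite order in Π′.** Put m = 3k+1 and m′ = 3k−1. Consider

P = 0, Q = (tᵐ − u)(1 − v t^(m′)),

with u and v small and nonzero. Let σ and σ′ be the commuting loops in which u and v, respectively, turn once around 0.

They are conjugate into Hₘ and H_(m′). Each acts on its Milnor lattice as the monodromy of a weighted homogeneous singularity, hence with finite order. The kernels of these actions are torsion, so σ and σ′ have finite order in Π′.

Let ξ be the loop (0, λQ), |λ| = 1, so that ζ = ξ³. The loop λ^(−6k)Q(λ²t) is contractible, because it comes from a loop in the simply connected group SL₂(ℂ) acting on binary forms. It equals

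λ² (tᵐ − λ^(−2m)u)(1 − λ^(2m′)v t^(m′)).

Hence ξ² = σ^(2m) σ′^(−2m′), and ζ has finite order.

Therefore H₂(Γ,ℚ) = H₂(Π′,ℚ) = 0. Together with §§4.2 and 4.3, this proves Theorem C. ∎

**Remark.** This group does satisfy (K). The first Pontryagin class of a maximal definite subbundle is nonzero on finite-index subgroups of O(Lₘ), by [B]. It is therefore nonzero on Hₘ, hence on Γ, and it is bounded by [Gr]. So the degree-four alternative in (K) really occurs.
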